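\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\DIV}{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}

\title[The principal frequency of a simply connected domain]{The principal frequency of a simply connected domain of given inradius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bottom of the Dirichlet spectrum of a simply connected planar domain of inradius $\rho$ is at least $j^2/\rho^2$. Here $j$ is the first positive zero of the Bessel function $J_{-3/4}$, so that $j^2=1.1204\dots$ The best constant in such an estimate is the Makai--Hayman constant, for which the lower bound had remained essentially at $0.6197$ since 1994. Its exact value is still unknown, but it is now determined within a factor smaller than two. The main tool is a sharp Wirtinger inequality on the boundary of a union of equal discs, which we derive from Toponogov's theorem on a convex surface in hyperbolic space. The same argument gives a family of Hardy inequalities with an inradius remainder.
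\end{abstract}

\maketitle

\section{Introduction}

For a domain $\Om\subsetneq\R^2$ we write $d(x)=\dist(x,\R^2\setminus\Om)$, and we denote the inradius and the bottom of the Dirichlet spectrum by
\[
\rho(\Om)=\sup_{\Om}d,\qquad
\lambda(\Om)=\inf\left\{\frac{\int_\Om|\nabla u|^2}{\int_\Om u^2}:\ u\in C_c^\infty(\Om),\ u\not\equiv0\right\}.
\]
This paper is concerned with the quantity
\begin{equation}\label{eq:MH}
C_{MH}=\inf\left\{\lambda(\Om)\,\rho(\Om)^2:\ \Om\text{ simply connected},\ \rho(\Om)<\infty\right\},
\end{equation}
known as the \emph{Makai--Hayman constant}. Whether it is positive, that is, whether a drum without holes must contain a large disc in order to produce a low tone, was asked by P\'olya and Szeg\H{o} \cite{PS}. Makai \cite{Makai} answered the question by proving $C_{MH}\ge1/4$. Unaware of his work, Hayman \cite{Hayman} obtained $1/900$ by a different method, and Osserman \cite{Osserman} recovered $1/4$. Another proof comes from Ancona's inequality \cite{Ancona},
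\begin{equation}\label{eq:Ancona}
\int_\Om|\nabla u|^2\ge\frac1{16}\int_\Om\frac{u^2}{d^2},\qquad u\in C_c^\infty(\Om),
\end{equation}
which holds on every simply connected $\Om\subsetneq\R^2$.

If the infimum in \eqref{eq:MH} is restricted to convex domains, its value is $\pi^2/4$ and the strip is extremal, by a theorem of Hersch \cite{Hersch}. Without convexity the strip is no longer extremal, and finding $C_{MH}$ is an open problem; see \cite{BB} for a recent account. Ba\~nuelos and Carroll \cite{BC} related it to the lifetime of Brownian motion and to the univalent Bloch--Landau constant, and showed that
\begin{equation}\label{eq:BC}
0.6197<C_{MH}<2.13 .
\end{equation}
The upper bound was slightly lowered in \cite{Brown,OP}. The only later improvement of the lower bound that we have found in the literature is due to van den Berg and Bucur \cite{vdBB}. They gain a factor very close to $1$, which they estimate from below by $1+10^{-16}$.

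In a convex domain, the sharp bound can be proved using only the derivative of $u$ in the direction of $\nabla d$. The next example shows why this is impossible in general.

\begin{example}[The tip of a slit]\label{ex:slit}
Suppose that near the origin $\Om$ coincides with the complement of the half-line $\{x_2=0,\ x_1\le0\}$. Then $d(x)=|x|$ on a half-disc contained in $\{x_1>0\}$. There, all the segments normal to the boundary issue from a single point. Since points have zero capacity, the boundary condition gives no Poincar\'e inequality along these segments with the weight $|x|$ of polar coordinates. For the same reason, $\R^2\setminus\mathbb Z^2$ has finite inradius and $\lambda=0$. What distinguishes the tip from a puncture is that the level curves of $d$ turn around it and then run along the slit. To exploit this, one has to use the derivative of $u$ tangent to those curves.
\end{example}

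We estimate this tangential derivative on all level curves, for an arbitrary simply connected domain, and obtain the following bound.

\begin{theorem}\label{thm:main}
Let $j$ be the first positive zero of the Bessel function $J_{-3/4}$. If $\Om\subset\R^2$ is a simply connected domain with $\rho(\Om)<\infty$, then
\[
\lambda(\Om)\ge\frac{j^2}{\rho(\Om)^2}.
\]
In particular, $C_{MH}\ge j^2>1.12$.
\end{theorem}

The domain need not be bounded, and nothing is assumed about its boundary. The theorem reduces the ratio between the upper and the lower bound in \eqref{eq:BC} from more than $3.4$ to less than $2$. It does not determine $C_{MH}$, and we do not expect $j^2$ to be optimal.

Theorem~\ref{thm:main} is an endpoint of a family of inequalities, whose other endpoint strengthens \eqref{eq:Ancona}. For $\nu\in[0,1/4]$, let $k_\nu$ be the first positive root of $J_\nu(k)+4kJ_\nu'(k)=0$.

\begin{theorem}\label{thm:family}
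Let $\Om\subset\R^2$ be a simply connected domain with $\rho=\rho(\Om)<\infty$, and let $\nu\in[0,1/4]$. Then every $u\in C_c^\infty(\Om)$ satisfies
\[
\int_\Om|\nabla u|^2\ge\Big(\frac1{16}-\nu^2\Big)\int_\Om\frac{u^2}{d^2}+\frac{k_\nu^2}{\rho^2}\int_\Om u^2 .
\]
\end{theorem}

One has $k_{1/4}=j$, and numerically $k_0^2\approx0.470$. Remainder terms in Hardy's inequality were introduced by Brezis and Marcus \cite{BM}. Theorem~\ref{thm:family} is a counterpart of the sharp inequalities of Avkhadiev and Wirths \cite{AW} for convex domains, in which $1/4$ replaces $1/16$ and $k_\nu$ is the first root of $J_\nu(k)+2kJ_\nu'(k)=0$.

The proof has two main parts. The first extends an observation of Hayman \cite{Hayman}: a circle of radius $t$ centered at a point outside $\Om$ cannot be contained in $\Om$, so $u$ vanishes somewhere on it, and Wirtinger's inequality holds there with constant $1/(4t^2)$. Hayman covers $\Om$ by discs and applies this on each of them, at the price of a large factor that accounts for their overlaps. We work instead on the boundary of the \emph{union} of the discs. This boundary consists of circular arcs meeting at corners. At a corner $a$ lying on the circles centered at $p$ and $q$, we let $\beta(a)\in(0,\pi/2)$ be half of the angle between $p-a$ and $q-a$.

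\begin{theorem}\label{thm:wirtinger}
Let $U$ be a connected union of finitely many open discs of radius $t$, such that no two of the bounding circles are tangent and no three have a common point. Let $u$ be a Lipschitz function on $\pa U$ that vanishes at some point of $\pa U$, and denote by $u'$ its derivative with respect to arc length. Then
\begin{equation}\label{eq:wirtinger}
\int_{\pa U}|u'|^2\,d\Hau^1+\frac1t\sum_{a\text{ corner}}\tan\beta(a)\,u(a)^2\ \ge\ \frac1{4t^2}\int_{\pa U}u^2\,d\Hau^1 .
\end{equation}
\end{theorem}

A single zero is enough, however long $\pa U$ is and however many components it has. Neither the constant nor the weight of the corners can be improved (Remark~\ref{rmk:sharp}). To prove \eqref{eq:wirtinger} we replace the discs by hemispheres, regarded as planes in hyperbolic space, as is customary in the study of circle patterns \cite[Chapter~13]{Thurston}. Their upper envelope is a convex surface, and so it has curvature at least $-1$. We then use the distance in this surface to construct a positive supersolution for \eqref{eq:wirtinger}.

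In the second part we replace the complement of $\Om$ by a finite subset $Z$ and integrate by parts along the rays issuing from the points of $Z$, in the manner of Hersch \cite{Hersch}. This leaves a positive term on the cut locus of $Z$, which has exactly the form of the corner term in \eqref{eq:wirtinger}. Combining the two estimates, we arrive at the following general inequality, from which Theorems~\ref{thm:main} and \ref{thm:family} follow by a choice of $g$.

\begin{theorem}\label{thm:hardy}
Let $\Om\subset\R^2$ be a simply connected domain with $\rho=\rho(\Om)<\infty$. Let $g\in C^1((0,\rho])$ satisfy $0\le g(t)\le 1/(2t)$, and set
\begin{equation}\label{eq:W}
W_g(t)=-g'(t)-g(t)^2-\frac{g(t)}{2t}.
\end{equation}
Then
\[
\int_\Om|\nabla u|^2\ge\int_\Om W_g(d)\,u^2\qquad\text{for all }u\in C_c^\infty(\Om).
\]
\end{theorem}

Integration by parts alone gives $g/t$ in place of $g/(2t)$ in \eqref{eq:W}, as for radial functions in the plane. Thus simple connectedness lowers the effective dimension from $2$ to $3/2$, where points have positive capacity.

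Section~\ref{sec:prel} fixes the notation and recalls the comparison theorem that we need. Theorems~\ref{thm:wirtinger} and \ref{thm:hardy} are proved in Sections~\ref{sec:wirtinger} and \ref{sec:hardy}. Theorems~\ref{thm:main} and \ref{thm:family} are deduced in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prel}

\subsection{Unions of discs and Voronoi cells}\label{sub:voronoi}
Given a nonempty finite set $Z\subset\R^2$, we put
\[
\delta(x)=\min_{p\in Z}|x-p|,\qquad U_t=\{\delta<t\}=\bigcup_{p\in Z}B_t(p),\qquad \Gamma_t=\{\delta=t\}=\pa U_t .
\]
The \emph{Voronoi cell} of $p\in Z$ is $V_p=\{x:\delta(x)=|x-p|\}$. It is a closed convex polygonal region with $p$ in its interior. The cells tile the plane and meet along the Voronoi edges. If $x$ is interior to the edge shared by $V_p$ and $V_q$, we define $\beta(x)\in(0,\pi/2]$ by
\begin{equation}\label{eq:beta}
\sin\beta(x)=\frac{|p-q|}{2\delta(x)} .
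\end{equation}
This is half of the angle between $p-x$ and $q-x$.

\begin{definition}
A radius $t>0$ is \emph{regular} if no two of the circles $\pa B_t(p)$, $p\in Z$, are tangent and no three have a common point. In this case, a \emph{corner} of $\Gamma_t$ is a point of $\Gamma_t$ that lies on two of the circles.
\end{definition}

All but finitely many radii are regular. For regular $t$, the set $\Gamma_t$ is a finite union of disjoint Jordan curves made of circular arcs, and its corners are the points where it crosses the Voronoi edges. Distinct components of $U_t$ then have disjoint closures.

The topology of $\Om$ will enter only through the next lemma.

\begin{lemma}\label{lem:top}
Let $\Om\subsetneq\R^2$ be a simply connected domain and let $K=\R^2\setminus\Om$. If a bounded open set $U$ meets $K$, then $\pa U$ meets $K$.
\end{lemma}

\begin{proof}
Otherwise $U\cap K$ would be a nonempty, proper, open and closed subset of $K\cup\{\infty\}$. But the complement of a simply connected domain in the Riemann sphere is connected.
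\end{proof}

\subsection{An inequality on a single arc}

\begin{lemma}\label{lem:arc}
Let $0<\alpha<\pi$ and $u\in H^1(0,2\alpha)$, and put $u_0=u(0)$, $u_1=u(2\alpha)$. Then
\[
\int_0^{2\alpha}\Big(|u'|^2-\frac{u^2}4\Big)\ge\frac{\cot\alpha}2\,(u_0^2+u_1^2)-\frac{u_0u_1}{\sin\alpha},
\]
with equality if $u''+u/4=0$.
\end{lemma}

\begin{proof}
The function
\[
y(x)=\frac{u_0\sin(\alpha-x/2)+u_1\sin(x/2)}{\sin\alpha}
\]
solves $y''+y/4=0$ and has the same boundary values as $u$. Hence the integral for $u$ is the sum of the integrals for $y$ and for $u-y$. The latter is nonnegative by Wirtinger's inequality, since $2\alpha<2\pi$. The former equals $u_1y'(2\alpha)-u_0y'(0)$, which is the right-hand side.
\end{proof}

\subsection{Hyperbolic polyhedral surfaces}\label{sub:hyp}
We use the half-space model $\HH^3=\{(x,h):x\in\R^2,\ h>0\}$. Its angles are the Euclidean ones, and its distance is given by
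\begin{equation}\label{eq:H3}
\cosh \dist_{\HH^3}\big((x,h),(y,k)\big)=1+\frac{|x-y|^2+(h-k)^2}{2hk}.
\end{equation}
The hemisphere $H_p=\{|x-p|^2+h^2=1\}$ is a totally geodesic plane, and its vertical projection onto $B_1(p)$ sends geodesics to chords. In particular, a compact convex polygon in $B_1(p)$ lifts to a convex hyperbolic polygon in $H_p$.

We shall use Toponogov's theorem in the following form.

\begin{theorem}\label{thm:toponogov}
Let $S$ be a compact connected surface with boundary, obtained by gluing finitely many convex hyperbolic polygons along their sides and endowed with its length metric. Assume that the total angle is at most $2\pi$ at each interior vertex and at most $\pi$ at each boundary vertex. If two shortest paths of lengths $d_1,d_2$ issue from the same point and form an angle $\theta$, then the distance $d_3$ between their other endpoints satisfies
\begin{equation}\label{eq:hinge}
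\cosh d_3\le\cosh(d_1-d_2)+2\sinh d_1\sinh d_2\,\sin^2(\theta/2).
\end{equation}
\end{theorem}

Indeed, the assumption on the angles means that $S$ has curvature at least $-1$ in the sense of Alexandrov, and \eqref{eq:hinge} is the global hinge comparison in such spaces. See \cite[\S\S2--3]{BGP} or \cite[Chapters~8 and 12]{AKP}, and \cite{LS} for a short proof of the globalization.

\section{Proof of Theorem~\ref{thm:wirtinger}}\label{sec:wirtinger}

The inequality is invariant under scaling, so we take $t=1$. Let $Z$ be the set of centers of the discs, so that $U=U_1$ and the radius $1$ is regular. Let $s\in\pa U$ be a zero of $u$.

Choose a finite set $A\subset\pa U$ that contains $s$ and all the corners, has at least three points on each component of $\pa U$, and divides $\pa U$ into arcs of length less than $\pi$. Each $a\in A$ has two neighbors $a^-,a^+\in A$ along $\pa U$. We denote by $2\alpha_a^\pm$ the length of the arc from $a$ to $a^\pm$, so that
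\[
0<\alpha_a^\pm<\pi/2,\qquad |a-a^\pm|=2\sin\alpha_a^\pm .
\]
Setting $\beta(a)=0$ when $a$ is not a corner, we define
\begin{equation}\label{eq:D}
D_a=\frac{\cot\alpha_a^-+\cot\alpha_a^+}2+\tan\beta(a).
\end{equation}
The core of the proof is the existence of a discrete supersolution.

\begin{proposition}\label{prop:super}
There are numbers $f_a$, $a\in A$, such that $f_s=0$ and, for every $a\ne s$,
\begin{equation}\label{eq:super}
f_a>0,\qquad \frac{f_{a^-}}{|a-a^-|}+\frac{f_{a^+}}{|a-a^+|}\le D_a\,f_a .
\end{equation}
\end{proposition}

When $U$ is a single disc one can take $f_a=|a-s|$, and \eqref{eq:super} amounts to Ptolemy's theorem. In general $f_a$ will be a renormalized exponential of the distance from $s$ to $a$, like Penner's $\lambda$-lengths \cite{Penner}, measured in a surface with cone points.

\begin{proof}
Throughout the proof, $\e>0$ is small and $r=\sqrt{1-\e^2}$.

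\smallskip
\textit{Step one: the surface $S_\e$.} For $a\in A$, let $m_a$ be the center of the circle through $a$ if $a$ is not a corner, and the midpoint of the two centers if it is. Let $a_\e$ be the point of the segment $[a,m_a]$, close to $a$, at which $\delta=r$. Since the radius $1$ is regular, the arcs and corners of $\Gamma_r$ are small perturbations of those of $\Gamma_1$. The corners of $\Gamma_r$ are the points $a_\e$ with $a$ a corner. The points $a_\e$, $a\in A$, divide $\Gamma_r$ into arcs whose central angles tend to the numbers $2\alpha_a^\pm<\pi$.

For $p\in Z$, the boundary of the convex set $V_p\cap\overline B_r(p)$ consists of some of these arcs and of segments of Voronoi edges. Replacing each arc by its chord, we obtain a convex polygon $Q_p\subset B_1(p)$. The central angles are less than $\pi$, so $p$ is interior to $Q_p$, and no point of $\pa V_p\cap\overline B_r(p)$ has been removed. We define
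\[
S_\e=\Big\{\big(x,\sqrt{1-\delta(x)^2}\,\big):\ x\in\bigcup_{p\in Z}Q_p\Big\}\subset\HH^3 .
\]
The part of $S_\e$ above $Q_p$ is a convex hyperbolic polygon in $H_p$, which we call the face of $p$. The faces are glued along the sides that lie above Voronoi edges. Thus $S_\e$ is a compact polyhedral surface with boundary. Its boundary vertices are the points
\[
X_a=(a_\e,\e),\qquad a\in A,
\]
and its boundary sides join $X_a$ to $X_{a^\pm}$.

The connected set $U$ is the union of the relatively closed sets $V_p\cap U$. Hence any two centers are joined by a chain $p_0,\dots,p_k$ in $Z$ for which there exist points $y_i\in V_{p_i}\cap V_{p_{i+1}}\cap U$. For small $\e$ we have $y_i\in Q_{p_i}\cap Q_{p_{i+1}}$, so the broken line $p_0\,y_0\,p_1\,y_1\cdots p_k$ lifts to a path in $S_\e$ that does not depend on $\e$. Therefore $S_\e$ is connected and, writing $\dist_\e$ for its length metric,
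\begin{equation}\label{eq:tops}
\dist_\e\big((p,1),(q,1)\big)\le C\qquad\text{for all }p,q\in Z,
\end{equation}
with $C$ independent of $\e$.

\smallskip
\textit{Step two: the angles of $S_\e$.} Near an interior vertex, $S_\e$ coincides with the boundary of
\[
M=\big\{(x,h)\in\HH^3:\ |x-p|^2+h^2\ge1\ \text{ for all }p\in Z\big\}.
\]
This set is an intersection of finitely many hyperbolic half-spaces, and it has nonempty interior. The face angles at a vertex of a convex polyhedron add up to at most $2\pi$, so the same holds at the interior vertices of $S_\e$.

We claim that the total angle $\Theta_a$ of $S_\e$ at $X_a$ satisfies
\begin{equation}\label{eq:Theta}
\Theta_a=2\e D_a+o(\e)\qquad\text{as }\e\to0 .
\end{equation}
Let $a_\e$ be a vertex of $Q_p$, let $n=(p-a_\e)/r$, and let $\tau$ be a unit vector orthogonal to $n$. At $a_\e$, the height function $\sqrt{1-|x-p|^2}$ has gradient $(r/\e)\,n$. Hence the direction $\cos\varphi\,n+\sin\varphi\,\tau$, with $|\varphi|<\pi/2$, lifts to the vector
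\[
\cos\varphi\,(n,r/\e)+\sin\varphi\,(\tau,0),
\]
tangent to $H_p$ at $X_a$. The vectors $(n,r/\e)$ and $(\tau,0)$ are orthogonal and have Euclidean lengths $1/\e$ and $1$. So the lifted direction forms the angle
\begin{equation}\label{eq:lift}
\arctan(\e\tan|\varphi|)
\end{equation}
with the lift of $n$.

Since $p$ is interior to $Q_p$, the two sides of $Q_p$ at $a_\e$ lie on opposite sides of $n$. The angle of the face is therefore the sum of two terms of the form \eqref{eq:lift}. For the chord from $a_\e$ to $(a^\pm)_\e$ we have $|\varphi|\to\pi/2-\alpha_a^\pm$, and the term is $\e\cot\alpha_a^\pm+o(\e)$. For a side contained in a Voronoi edge, which points towards $m_a$, we have $|\varphi|\to\beta(a)$, and the term is $\e\tan\beta(a)+o(\e)$.

If $a$ is not a corner, then $X_a$ belongs to one face, whose sides at $X_a$ lie above the two chords. If $a$ is a corner, then $X_a$ belongs to two faces, each having one side above a chord and one above the Voronoi edge. In both cases the sum is \eqref{eq:Theta}. In particular $\Theta_a<\pi$ for small $\e$, and Theorem~\ref{thm:toponogov} applies to $S_\e$.

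\smallskip
\textit{Step three: distances between boundary vertices.} For $a,b\in A$ we set
\[
F_\e(a,b)=\e\exp\big(\tfrac12\dist_\e(X_a,X_b)\big).
\]
We have $\dist_\e\ge\dist_{\HH^3}$, with equality for two points of the same face. In particular, the boundary sides of $S_\e$ are shortest paths. By \eqref{eq:H3},
\[
\cosh\dist_{\HH^3}(X_a,X_b)=1+\frac{|a_\e-b_\e|^2}{2\e^2},
\]
and consequently
\begin{equation}\label{eq:Flimits}
\liminf_{\e\to0}F_\e(a,b)\ge|a-b|,\qquad \lim_{\e\to0}F_\e(a,a^\pm)=|a-a^\pm| .
\end{equation}
If $X_a$ belongs to the face of $p$, then \eqref{eq:H3} also gives $\cosh\dist_\e(X_a,(p,1))=1/\e$. Together with \eqref{eq:tops}, this yields $\dist_\e(X_a,X_b)\le2\log(2/\e)+C$. Hence $F_\e$ is bounded, and
\begin{equation}\label{eq:logs}
\dist_\e(X_a,X_b)=2\log(1/\e)+O(1)\qquad\text{whenever }a\ne b .
\end{equation}

\smallskip
\textit{Step four: comparison.} For each $a\ne s$, choose a shortest path in $S_\e$ from $X_a$ to $X_s$. It divides the angle at $X_a$ into two parts. That is, the angles $\theta_a^\pm\ge0$ that it forms with the sides $[X_a,X_{a^\pm}]$ satisfy
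\[
\theta_a^-+\theta_a^+=\Theta_a .
\]
By Step three and \eqref{eq:Theta}, there is a sequence $\e\to0$ along which all the limits
\[
f_a=\lim F_\e(s,a)\quad(a\in A),\qquad \eta_a^\pm=\lim\frac{\theta_a^\pm}{2\e}\quad(a\ne s)
\]
exist and are finite. Clearly $f_s=0$. For $a\ne s$ we have $f_a\ge|a-s|>0$ by \eqref{eq:Flimits}, and $\eta_a^-+\eta_a^+=D_a$ by \eqref{eq:Theta}.

Fix $a\ne s$ and apply \eqref{eq:hinge} at $X_a$, with
\[
d_1=\dist_\e(X_a,X_s),\qquad d_2=\dist_\e(X_a,X_{a^\pm}),\qquad d_3=\dist_\e(X_s,X_{a^\pm}).
\]
The difference $d_1-d_2$ is bounded by \eqref{eq:logs}, so
\[
\tfrac12e^{d_3}\le O(1)+\tfrac18e^{d_1}e^{d_2}(\theta_a^\pm)^2 .
\]
Multiplying by $2\e^2$, we obtain
\[
F_\e(s,a^\pm)^2\le O(\e^2)+F_\e(s,a)^2\,F_\e(a,a^\pm)^2\Big(\frac{\theta_a^\pm}{2\e}\Big)^2 .
\]
In the limit this becomes $f_{a^\pm}\le f_a\,|a-a^\pm|\,\eta_a^\pm$. Dividing by $|a-a^\pm|$ and adding the two inequalities gives \eqref{eq:super}.
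\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wirtinger}]
Write $u_a=u(a)$, and let $\mathcal N$ be the set of unordered pairs of neighbors in $A$. We apply Lemma~\ref{lem:arc} on each of the arcs into which $A$ divides $\pa U$. Recalling \eqref{eq:D}, we find
\begin{equation}\label{eq:discrete}
\int_{\pa U}\Big(|u'|^2-\frac{u^2}4\Big)d\Hau^1+\sum_{a\in A}\tan\beta(a)\,u_a^2
\ge\sum_{a\in A}D_au_a^2-\sum_{\{a,b\}\in\mathcal N}\frac{2u_au_b}{|a-b|}.
\end{equation}
The pairs containing $s$ do not contribute to the last sum, because $u_s=0$. For the other pairs,
\[
2u_au_b\le\frac{f_b}{f_a}\,u_a^2+\frac{f_a}{f_b}\,u_b^2 .
\]
Since $f_s=0$, it follows from \eqref{eq:super} that
\[
\sum_{\{a,b\}\in\mathcal N}\frac{2u_au_b}{|a-b|}
\le\sum_{a\ne s}\frac{u_a^2}{f_a}\Big(\frac{f_{a^-}}{|a-a^-|}+\frac{f_{a^+}}{|a-a^+|}\Big)
\le\sum_{a\ne s}D_au_a^2 .
\]
Thus the right-hand side of \eqref{eq:discrete} is nonnegative, which is \eqref{eq:wirtinger} for $t=1$.
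\end{proof}

\begin{remark}\label{rmk:sharp}
For a single unit disc, equality holds in \eqref{eq:wirtinger} when $u(x)=|x-s|$. Now add a second unit disc that overlaps the first and whose closure does not contain $s$. It creates two corners $a,b$ with the same angle $\beta$. It also replaces an arc of length $2\alpha$, where $\alpha=\pi/2-\beta$, by an arc of length $2\pi-2\alpha$. On the new arc, let $u$ solve $u''+u/4=0$ with unchanged values at $a$ and $b$. By Lemma~\ref{lem:arc}, the integral of $|u'|^2-u^2/4$ decreases by
\[
\cot\alpha\,\big(u(a)^2+u(b)^2\big)=\tan\beta\,\big(u(a)^2+u(b)^2\big).
\]
So equality holds again, and the weight $\tan\beta$ cannot be lowered for any value of $\beta$.
\end{remark}

\section{Proof of Theorem~\ref{thm:hardy}}\label{sec:hardy}

Let $K=\R^2\setminus\Om$. We fix $u\in C_c^\infty(\Om)$ and extend it by zero to $\R^2$. We first prove the inequality with the distance from a finite subset of $K$ in place of $d$, using the notation of Section~\ref{sub:voronoi}.

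\begin{proposition}\label{prop:finite}
Let $Z\subset K$ be finite and nonempty, and let $T>0$ be such that $\delta\le T$ on $\spt u$. If $g\in C^1((0,T])$ satisfies $0\le g(t)\le1/(2t)$, then
\[
\int|\nabla u|^2\ge\int_{\spt u} W_g(\delta)\,u^2 .
\]
\end{proposition}

\begin{proof}
Extend $g$ to a $C^1$ function on $(0,\infty)$; the choice of the extension is irrelevant. In the interior of $V_p$ we set $n=\nabla\delta=(x-p)/|x-p|$ for $x\ne p$, and we let $\tau$ be the rotation of $n$ by $\pi/2$. Then $|\nabla u|^2=(\pa_nu)^2+(\pa_\tau u)^2$ almost everywhere. For regular $t$ we write
\[
E(t)=\sum_{a\text{ corner of }\Gamma_t}\tan\beta(a)\,u(a)^2 .
\]

\textit{Step one: the normal derivative.} In $V_p\setminus\{p\}$ we have $\DIV n=1/\delta$. With $g$ and $g'$ evaluated at $\delta$, this gives
\[
(\pa_nu)^2\ge 2g\,u\,\pa_nu-g^2u^2=\DIV\big(g\,u^2\,n\big)-\Big(g'+g^2+\frac g\delta\Big)u^2 .
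\]
The function $u$ has compact support and vanishes near $Z$, so we may apply the divergence theorem in each cell. On the edge shared by $V_p$ and $V_q$, the outer normal of $V_p$ is $(q-p)/|q-p|$. By \eqref{eq:beta}, its scalar product with $(x-p)/|x-p|$ is $\sin\beta(x)$. The cell $V_q$ gives the same contribution. If $\mathcal E$ denotes the union of the edges, summing over the cells yields
\[
\int(\pa_nu)^2\ge2\int_{\mathcal E}g\,u^2\sin\beta\,d\Hau^1-\int\Big(g'+g^2+\frac g\delta\Big)u^2 .
\]
The derivative of $\delta$ along an edge has modulus $\cos\beta$, and it vanishes at no more than one point of the edge. Taking $t=\delta$ as the variable of integration on $\mathcal E$, we get
\begin{equation}\label{eq:normal}
\int(\pa_nu)^2\ge\int_0^T2g(t)E(t)\,dt-\int\Big(g'+g^2+\frac g\delta\Big)u^2 .
\end{equation}

\textit{Step two: the tangential derivative.} Let $t\in(0,T]$ be regular. Each component $U$ of $U_t$ is bounded and contains a point of $Z\subset K$. By Lemma~\ref{lem:top}, $u$ vanishes at some point of $\pa U$. We apply Theorem~\ref{thm:wirtinger} to every component and add the results:
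\[
\int_{\Gamma_t}(\pa_\tau u)^2\,d\Hau^1+\frac{E(t)}t\ge\frac1{4t^2}\int_{\Gamma_t}u^2\,d\Hau^1 .
\]
Multiplying by $2t\,g(t)$, which lies in $[0,1]$, we obtain
\[
\int_{\Gamma_t}(\pa_\tau u)^2\,d\Hau^1+2g(t)E(t)\ge\frac{g(t)}{2t}\int_{\Gamma_t}u^2\,d\Hau^1 .
\]
This holds for all but finitely many $t\in(0,T]$, and $|\nabla\delta|=1$ almost everywhere. By the coarea formula,
\begin{equation}\label{eq:tangential}
\int(\pa_\tau u)^2+\int_0^T2g(t)E(t)\,dt\ge\int\frac{g}{2\delta}\,u^2 .
\end{equation}
The integral of $2gE$ is finite, being an integral of a bounded function with compact support over $\mathcal E$. It cancels when we add \eqref{eq:normal} and \eqref{eq:tangential}, and what remains is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardy}]
Given $\e>0$, cover $\spt u$ by finitely many discs of radius $\e/2$, and for each of their centers choose a nearest point of $K$. The chosen points form a finite set $Z\subset K$, whose distance function $\delta_\e$ satisfies
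\[
d\le\delta_\e\le d+\e\le\rho+\e\qquad\text{on }\spt u .
\]
Let $\sigma=\rho/(\rho+\e)$ and $g_\e(t)=\sigma g(\sigma t)$. On $(0,\rho+\e]$ we have $0\le g_\e(t)\le1/(2t)$ and $W_{g_\e}(t)=\sigma^2W_g(\sigma t)$. Proposition~\ref{prop:finite} therefore gives
\[
\int_\Om|\nabla u|^2\ge\sigma^2\int_{\spt u}W_g(\sigma\delta_\e)\,u^2 .
\]
As $\e\to0$, the functions $\sigma\delta_\e$ converge to $d$ uniformly on $\spt u$, and their values stay in a compact subset of $(0,\rho]$. Since $W_g$ is continuous, we can pass to the limit.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:family}}\label{sec:main}

The facts about Bessel functions used below can be found in \cite{Watson}.

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Let $j_{\nu,1}<j_{\nu,2}<\dots$ be the positive zeros of $J_\nu$. The function
\[
G(x)=\frac{xJ_\nu'(x)}{J_\nu(x)}=\nu-2\sum_{i\ge1}\frac{x^2}{j_{\nu,i}^2-x^2}
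\]
decreases strictly from $\nu$ to $-\infty$ on $(0,j_{\nu,1})$. Hence $k_\nu$ is the unique point of this interval at which $G=-1/4$. We put $k=k_\nu/\rho$ and, for $0<t\le\rho$,
\[
\phi(t)=t^{1/4}J_\nu(kt)>0,\qquad g(t)=\frac{\phi'(t)}{\phi(t)}=\frac1t\Big(\frac14+G(kt)\Big).
\]
Then $0\le t\,g(t)\le\frac14+\nu\le\frac12$, so $g$ is admissible in Theorem~\ref{thm:hardy}. Bessel's equation takes the form
\[
\phi''+\frac{\phi'}{2t}+\Big(k^2+\frac{1/16-\nu^2}{t^2}\Big)\phi=0 .
\]
Since $g'+g^2=\phi''/\phi$, we conclude that
\[
W_g(t)=-\frac1\phi\Big(\phi''+\frac{\phi'}{2t}\Big)=\frac{1/16-\nu^2}{t^2}+\frac{k_\nu^2}{\rho^2},
\]
and Theorem~\ref{thm:hardy} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The recurrence relations give
\[
J_{1/4}(x)+4xJ_{1/4}'(x)=4xJ_{-3/4}(x),
\]
so $k_{1/4}=j$. Theorem~\ref{thm:family} with $\nu=1/4$ then states that $\lambda(\Om)\ge j^2/\rho(\Om)^2$.

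It remains to check that $j^2>1.12$. With $y=x^2$, the function $J_{-3/4}(x)$ is a positive multiple of
\[
x^{-3/4}\sum_{n\ge0}\frac{(-y)^n}{\prod_{i=1}^ni(4i-3)}
=x^{-3/4}\Big(1-y+\frac{y^2}{10}-\frac{y^3}{270}+\frac{y^4}{14040}-\cdots\Big).
\]
For $0<y\le1.12$ the terms alternate in sign and decrease in modulus from $n=1$ on. The series is therefore at least
\[
1-y+\frac{y^2}{10}-\frac{y^3}{270}.
\]
This polynomial is decreasing on $[0,1.12]$, and its value at $1.12$ is
\[
0.00544-\frac{1.404928}{270}>0.0002 .
\]
Hence $J_{-3/4}$ has no positive zero $x$ with $x^2\le1.12$.
\end{proof}

\end{document}
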